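\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathrm N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Per}{Per}
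\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arccot}{arccot}

\title{Divisorial Stability Conditions on the Whole Ample Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a surface, every $B$-field and every ample class determine a Bridgeland
stability condition. We prove the same statement for every smooth complex
projective variety, after multiplying the central charge by one fixed real
class. Thus the whole complexified ample cone embeds in the stability
manifold. Without the correction, the stability conditions exist over a full
translate of the nef cone and satisfy a support inequality that is independent
of the polarization.

The proof combines a positivity argument for symmetric powers of vector bundles,
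a monotonicity estimate for masses, and a Bochner tube theorem for stability
conditions. As a consequence, the Harder--Narasimhan phases of a line bundle in
the large-scaling limit are bounded, in every dimension, by Poisson integrals of
its $q$-ampleness index.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Throughout, $X$ is a connected smooth complex projective variety of dimension
$n\geq1$. We write $\N=\bigoplus_j\N^j$ for its ring of real algebraic cycles
modulo numerical equivalence, so that $\N^1=\NS(X)_\R$, and
$\Amp\subset\Nef\subset\N^1$ for the ample and nef cones. Let $\Stab(X)$ be
Bridgeland's manifold \cite{Bridgeland} of stability conditions on
$\mathrm D^{\mathrm b}(X)$ with the support property for the full numerical
Grothendieck group. Every central charge has the form
\[
  Z_u(E):=-\int_X u\ch(E)
\]
for a unique $u\in\N_\C$, which we call the \emph{class} of the stability
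condition. A stability condition is \emph{geometric} if all skyscraper sheaves
$\cO_x$ are stable of phase $1$. For a line bundle $M$, we denote by
$\sigma\otimes M$ the image of $\sigma$ under the autoequivalence $-\otimes M$.

If $X$ is a surface, there is a stability condition of class $e^{-B-i\omega}$ for
all $B\in\N^1$ and all $\omega\in\Amp$ \cite{BriK3,AB}. These divisorial stability
conditions are the setting of the Arcara--Miles conjecture on line bundles
\cite{AM}. M\"akel\"a \cite{Makela} proved its effective-divisor form. Following
Stoppa \cite{Stoppa} and Fan \cite{Fan}, he deduced that stability under all
integral scalings of $(B,\omega,L)$ is equivalent to numerical semistability for the deformed
Hermitian--Yang--Mills (dHYM) equation. A relation between the dHYM equation and
Bridgeland stability is expected in all dimensions \cite{CY}. To formulate such
statements at every scale, one first needs stability conditions for all
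$(B,\omega)$.

Bayer, Macr\`i and Toda conjectured that these exist, and reduced the case of
threefolds to a generalized Bogomolov--Gieseker inequality \cite{BMT}. That
inequality holds in special cases, such as abelian threefolds \cite{BMS}, but
contractible divisors give counterexamples \cite{Schmidt,MS}. It was then
proposed to insert a correction term, and this was carried out for Fano
threefolds with the anticanonical polarization \cite{BMSZ,Piyaratne}.

Building on work of Liu \cite{Liu}, Li proved that $\Stab(X)$ is never empty
\cite{Li}. See \cite{LLL,CF} for further developments and \cite{Cheng,GRRZ} for
the full support property. Li's stability conditions lie far out on the ray
spanned by one very ample class, beyond a threshold that depends on the
projective embedding. In dimension three they yield Bogomolov--Gieseker type
inequalities at large volume \cite{CF,LLPZ}. For threefolds with trivial canonical
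bundle, the preprint \cite{OpenAI} obtains the exact class $e^{-B-i\omega}$ above
a threshold valid on an open set of twists and ample directions. These
existence results concern large volume, and do not give uniform control as
$\omega$ approaches the boundary of the ample cone.

Our main theorem removes both restrictions. The correction is a single real
class, independent of $B$ and $\omega$.

\begin{theorem}\label{thm:main}
Let $H$ be a very ample divisor class on $X$, and put $A=RH$ with $R$
sufficiently large. There is a holomorphic embedding
\[
  \N^1+i\Amp\longrightarrow\Stab(X),\qquad
  B+i\omega\longmapsto\sigma_{B,\omega},
\]
with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
  \item The central charge of $\sigma_{B,\omega}$ is
  \[
    Z_{B,\omega}(E)=-\int_Xe^{-B-i\omega}\cos(A)\ch(E),
    \qquad \cos(A)=1-\frac{A^2}{2}+\frac{A^4}{24}-\cdots.
  \]
  \item Every $\sigma_{B,\omega}$ is geometric.
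  \item For every line bundle $M$, one has
  $\sigma_{B,\omega}\otimes M=\sigma_{B+c_1(M),\omega}$.
\end{enumerate}
\end{theorem}

On a threefold the correction is the single curve class $A^2/2$.

If the correction is omitted, or prescribed in advance, we obtain a full
neighborhood of the large-volume limit. Fix a norm on each $\N^j_\C$.

\begin{theorem}\label{thm:large}
Let $H$ be a very ample divisor class, and let $U$ be a bounded continuous
function of $(B,\omega)$ with values in $1+\N^{>0}_\C$. There are constants
$R_1,C$ and a continuous family of geometric stability conditions of class
$e^{-B-i\omega}U(B,\omega)$, defined for all $B\in\N^1$ and all
$\omega\in R_1H+\Nef$. If $R\geq R_1$ and $\omega-RH$ is nef, then every
semistable object $E$ satisfies
\begin{equation}\label{eq:uniform-support}
  \bigl|\bigl(e^{-B-i\omega}\ch(E)\bigr)_{n-j}\bigr|
  \leq CR^{-j}\abs{Z(E)}\qquad(0\leq j\leq n).
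\end{equation}
\end{theorem}

This includes $U=1$, $U=\sqrt{\td X}$, the $\widehat\Gamma$-class, and any quantum
correction of this form that stays bounded. The constant in \eqref{eq:uniform-support}
does not depend on $E$, $B$, $\omega$ or $R$.

Since the family of Theorem~\ref{thm:main} reaches down to $\omega=0$, its phases
can be estimated from their boundary values. We apply this to line bundles.
Following Totaro \cite{Totaro}, a line bundle $M$ is \emph{$q$-ample} if, for each
coherent sheaf $F$, one has $H^i(F\otimes M^m)=0$ for $i>q$ and $m\gg0$. A class
$\beta\in\N^1$ is $q$-ample if $\beta-c\,c_1(M)$ is ample for some such $M$ and some
$c>0$. Let $q(\beta)\in\{0,\dots,n\}$ be the least $q$ for which $\beta$ is
$q$-ample.

\begin{corollary}\label{cor:line-bundles}
Let $L$ be a line bundle, let $B\in\N^1$ and $\omega\in\Amp$, and set
$\alpha:=c_1(L)-B$. Let $\phi_k^+$ and $\phi_k^-$ be the largest and smallest
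Harder--Narasimhan phases of $L^{k}$ for $\sigma_{kB,k\omega}$. Then
\begin{align*}
  \liminf_{k\to\infty}\phi^-_k
  &\geq1-\frac1\pi\int_\R\frac{q(\alpha-x\omega)}{1+x^2}\,dx,\\
  \limsup_{k\to\infty}\phi^+_k
  &\leq1-n+\frac1\pi\int_\R\frac{q(x\omega-\alpha)}{1+x^2}\,dx.
\end{align*}
In particular, $\phi_k^+-\phi_k^-\to0$ if $q(\beta)+q(-\beta)=n$ for almost every
$\beta$ on the line $\alpha+\R\omega$.
\end{corollary}

On a surface, $q(\beta)+q(-\beta)>2$ exactly when $\beta$ or $-\beta$ is
pseudoeffective but not ample \cite[Theorem~9.1]{Totaro}. This can happen on a
subset of positive measure of the line only if there are negative curves. Thus
Corollary~\ref{cor:line-bundles} is an asymptotic form, in all dimensions, of the
principle of \cite{AM,Makela} that line bundles are destabilized only by
negativity. It places no restriction on the phase and assumes no solution of the
dHYM equation.

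The last assertion applies, for instance, to varieties of Picard rank one and to
homogeneous varieties. In the homogeneous case the invariant representative of
$\alpha$ has constant eigenvalues $\lambda_j$ with respect to that of $\omega$, and
the Andreotti--Grauert theorem gives
$\phi_k^\pm\to1-\frac1\pi\sum_j\arccot\lambda_j$. The sum is the Lagrangian phase
that appears in the dHYM equation.

\begin{remark}
Our thresholds are not explicit, and we do not treat transcendental K\"ahler
classes. We do not describe the hearts as iterated tilts.
Corollary~\ref{cor:line-bundles} controls the limiting phases only. It does not
assert that $L^k$ is stable for a given $k$.
\end{remark}

The proof of Theorem~\ref{thm:main} has four steps. First we bound the support
constant along Li's ray, with the correct power of the volume in each degree.
Next we show that the logarithm of the support constant is subharmonic in
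holomorphic families. Its maximum over all $B$-fields is then convex in $\omega$,
and so is the set of $\omega$ over which the family exists. This is modelled on
Bochner's tube theorem and the continuity principle of several complex variables
\cite[Chapter~II]{Hormander}. Third, masses almost increase when an ample class is
added to $\omega$. This produces rays in a dense set of ample directions, and
convexity fills in a translate of the nef cone. Finally, we keep the real part
$\cos(A)$ of $e^{-iA}$ fixed and deform the imaginary part, in the spirit of Li's
real reduction \cite{LiReal}. This reaches arbitrarily small multiples of $H$, and
convexity gives the whole cone.

Section~\ref{sec:preliminaries} sets up the deformation estimates. The four steps
occupy Sections~\ref{sec:ray}--\ref{sec:small}, with Theorem~\ref{thm:large} proved
in Section~\ref{sec:large} and Theorem~\ref{thm:main} in Section~\ref{sec:small}.
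Line bundles are treated in Section~\ref{sec:consequences}.

\section{Deformations and periodic stability conditions}\label{sec:preliminaries}

\subsection{Norms and deformation estimates}

For $x\in\N_\C$ put $\abs x=\sum_j\abs{x_j}$. After rescaling the norms, we may
assume that $\abs1=1$, $\abs{xy}\leq\abs x\abs y$ and $\abs{\int x}\leq\abs{x_n}$.
For $R\geq1$, let $\psi_R$ be the ring automorphism that multiplies $\N^j_\C$ by
$R^j$, and put
\[
  \abs x_R:=R^n\abs{\psi_R^{-1}x}=\sum_jR^{n-j}\abs{x_j}.
\]
Then
\begin{equation}\label{eq:norms}
  \Bigl|\int_X x\Bigr|\leq\abs x_R,\qquad
  \abs{ax}_R\leq\abs{\psi_R^{-1}a}\,\abs x_R,
\end{equation}
and $\abs{\psi_R^{-1}a}\leq R^{-j}\abs a$ for $a\in\N_\C^{\geq j}$. If $Z=Z_u$, we
write $Z(aE):=Z_{ua}(E)$.

For $\sigma=(Z,\cP)$, let $m_\sigma(E)$ be the mass and $\phi^\pm_\sigma(E)$ the
extreme Harder--Narasimhan (HN) phases of $E$. Let $\dist$ denote the distance
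between slicings. For a linear form $W$, put
\[
  \norm W_\sigma:=\sup_{E\neq0}\frac{\abs{W(E)}}{m_\sigma(E)}.
\]
By the triangle inequality, suprema of this kind can be computed on semistable,
or on stable, objects. We use the following standard facts.

\begin{enumerate}[label=\textup{(S\arabic*)}]
\item The map $\sigma\mapsto Z$ is a local homeomorphism, and it has a continuous
section through $\sigma$ over the ball $\norm{W-Z}_\sigma<\sin(\pi/8)$. Lifts of
paths are unique, and two stability conditions with the same charge and
$\dist<1$ are equal. See \cite[Sections~6--7]{Bridgeland},
\cite[Lemma~4.5]{BriK3} and \cite{Bayer}.
\item The functions $\phi^\pm_\sigma(E)$ and $\log m_\sigma(E)$ are continuous in
$\sigma$, uniformly in $E$ \cite[Proposition~8.1]{Bridgeland}. Stability of $E$ is
an open condition and semistability is a closed one \cite[Section~9]{BriK3}.
\item Along a compact path with real-analytic charge $Z_t$, the HN filtration of
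a fixed object changes at only finitely many times; see \cite[Section~9]{BriK3}
and \cite[Section~4]{HLR}. Between these times, each factor $E_j$ satisfies
\[
  \frac d{dt}\bigl(\log\abs{Z_t(E_j)}+i\pi\phi_t(E_j)\bigr)
  =\frac{\dot Z_t(E_j)}{Z_t(E_j)}.
\]
\end{enumerate}

The next lemma integrates (S3), as in \cite[Lemma~2.5]{CF}.

\begin{lemma}\label{lem:ball}
If $\rho:=\norm{W-Z}_\sigma<1$, the segment from $Z$ to $W$ lifts to a path starting
at $\sigma$. Its endpoint $\sigma'$ depends continuously on $(\sigma,W)$, and
$m_{\sigma'}\geq(1-\rho)m_\sigma$. If $\rho\leq\frac12$, then
$\dist(\sigma,\sigma')\leq\rho$.
\end{lemma}

\begin{proof}
Let $\sigma_t$ be the lift, as far as it exists. Put $g(t)=\norm{W-Z}_{\sigma_t}$
and $h(t)=\exp\int_0^tg$. By (S3), $m_\sigma\leq h(t)m_{\sigma_t}$. Hence
$g\leq\rho h$ and $h'\leq\rho h^2$, so $h(t)\leq(1-\rho t)^{-1}$. Thus $g$ stays
bounded, and (S1) extends the lift to $t=1$. By (S3) again,
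\[
  \dist(\sigma,\sigma')\leq\frac1\pi\int_0^1g\leq-\frac1\pi\log(1-\rho).
\]
Continuity follows from unique path lifting.
\end{proof}

Fix $\eps_X>0$ such that every non-zero component $\ch_j(E)$ of a Chern character
has norm at least $\eps_X$. This is possible because these components lie in a
lattice.

\begin{lemma}\label{lem:points}
Consider a connected set of stability conditions with classes
$u\in1+\N_\C^{>0}$. Suppose that for each of them there is $R\geq1$ such that
$\abs{u\ch(E)}_R\leq\eps_XR\abs{Z(E)}$ for all semistable $E$. If one of them is
geometric, then all are.
\end{lemma}

\begin{proof}
Let $E$ be semistable, and let $\ch_j(E)$ be its first non-zero component. It is
also the first non-zero component of $u\ch(E)$. If $j<n$, the hypothesis gives
$\abs{Z(E)}\geq1$. If $j=n$, then $Z(E)=-\chi(E)$ is a non-zero integer. Since
$Z(\cO_x)=-1$, the sheaf $\cO_x$ is never strictly semistable. Now apply (S2).
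\end{proof}

\subsection{Periodic stability conditions}

Let $\sigma$ have class $u$, with non-zero constant term. We call $\sigma$
\emph{periodic} if there is a continuous family $(\sigma^B)_{B\in\N^1}$, with
$\sigma^B$ of class $ue^{-B}$, such that
\[
  \sigma^0=\sigma,\qquad \sigma^{B+c_1(M)}=\sigma^B\otimes M
  \quad\text{for all line bundles }M.
\]
The family is unique, and each $\sigma^B$ is again periodic. Let
$\Per\subset\Stab(X)$ be the set of periodic stability conditions, and define
\[
  K_R(\sigma):=\sup_{B}\,\sup_{E\neq0}
  \frac{\abs{ue^{-B}\ch(E)}_R}{m_{\sigma^B}(E)}.
\]
The inner supremum is finite by the support property. It is continuous in $B$
and periodic under the N\'eron--Severi lattice. Hence $1\leq K_R(\sigma)<\infty$.
Note that $K_R$ is non-decreasing in $R$.

\begin{lemma}\label{lem:perturb}
Let $\sigma\in\Per$ have class $u$. Let $a\in\N_\C$ satisfy $\abs{a_0-1}<1$ and
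\[
  \rho:=\sup_B\norm{Z_{u(a-1)e^{-B}}}_{\sigma^B}<1.
\]
Then the stability condition $\sigma\langle a\rangle$ of class $ua$ given by
Lemma~\ref{lem:ball} is periodic, and
\[
  K_R(\sigma\langle a\rangle)\leq\frac{\abs{\psi_R^{-1}a}}{1-\rho}K_R(\sigma).
\]
Moreover, one always has $\rho\leq K_R(\sigma)\abs{\psi_R^{-1}(a-1)}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:ball} to each $\sigma^B$. The resulting family is continuous,
and it is equivariant by uniqueness of lifts. The estimates follow from
\eqref{eq:norms}.
\end{proof}

It follows that $\Per$ is open, and that $K_R$ and $(\sigma,B)\mapsto\sigma^B$ are
continuous. It also follows that a lift to $\Per$ of a path of invertible classes
can be continued for as long as $K_R$ stays bounded.

We shall also multiply the real and imaginary parts of a central charge by two
positive constants. Such a \emph{rescaling} preserves stable and semistable
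objects, fixes the phases in $\frac12\mathbb Z$, and preserves $\Per$ because
$e^{-B}$ is real.

\section{Uniform support along one ray}\label{sec:ray}

Embed $\iota\colon X\hookrightarrow\PP^d$ by the very ample class $H$. We start
from the following known results.

\begin{theorem}\label{thm:Li}
For large real $R$, there are continuous families of geometric stability
conditions on $\PP^d$ and on $X$, with the support property for the lattice
$K_0(\PP^d)$, such that $\iota_*$ preserves semistable objects and their phases.
The family $\tau_R=(Z,\cP)$ on $X$ has class $\td(N_{X/\PP^d})^{-1}e^{-iRH}$.
Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
  \item $\abs{\phi^\pm(E(1))-\phi^\pm(E)}\leq d/(\pi R)$ for all $E\neq0$.
  \item $\cO_{\PP^d}(k)$ is semistable of phase $1-\frac d\pi\arccot(k/R)$.
\end{enumerate}
\end{theorem}

Existence is \cite[Theorems~6.3 and~6.5]{Li}, extended to real parameters in
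\cite[Theorems~5.6 and~6.2]{LLL}. Part (a) is \cite[Theorem~2.4 and the proof of
Corollary~2.9]{CF}, extended from rational $R$ by continuity. The family on $\PP^d$
is defined by pulling objects back to a power of an elliptic curve, so (b) follows
from the stability and phases of line bundles there \cite[Section~4]{LLL}. We also
use that every geometric stability condition on $X$ satisfies
\begin{equation}\label{eq:amplitude}
  \cP((0,1])\subset\mathrm D^{[-n,0]},\qquad\Coh(X)\subset\cP([-n,1]);
\end{equation}
see \cite[Lemma~2.11]{FLZ}. Below, $C$ denotes constants independent of $R$ and of
the object $E$, and regularity is meant in the sense of Castelnuovo--Mumford.

\begin{lemma}\label{lem:tensor}
Let $W$ be a vector bundle on $X$ such that $W$ and $W^\vee$ are $m$-regular, with
$m\geq1$. If $E$ is $\tau_R$-semistable of phase $\phi$, then
\[
  E\otimes W\in\cP([\phi-Cm/R,\ \phi+Cm/R]),
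\]
where $C$ depends only on $\iota$.
\end{lemma}

\begin{proof}
We may assume $\phi\in(0,1]$. Let $\cO_X$ be $r$-regular, with $r\geq1$. The kernel
of the surjection $H^0(W(m))\otimes\cO_X(-m)\to W$ is $(m+r)$-regular. Iterating, we
get an exact sequence of vector bundles
\[
  0\longrightarrow W'\longrightarrow P_n\longrightarrow\cdots
  \longrightarrow P_0\longrightarrow W\longrightarrow0,
\]
where $P_j$ is a sum of copies of $\cO_X(-m-jr)$. By Theorem~\ref{thm:Li}(a), each
$E\otimes P_j[j]$ has phases at least $\phi-Cm/R$. By \eqref{eq:amplitude},
$E\otimes W'[n+1]$ has phases at least $1$. This proves the lower bound. The upper
bound follows from the lower bound for $W^\vee$, because
$\operatorname{Hom}(F,E\otimes W)=\operatorname{Hom}(F\otimes W^\vee,E)$.
\end{proof}

The full support property of $\tau_R$ is due to Cheng \cite{Cheng}, and weighted
estimates for Hilbert coefficients appear in \cite{Xu}. We need weighted estimates
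for all algebraic classes.

\begin{proposition}\label{prop:support}
Let $u$ be the class of $\tau_R$. For large $R$, every $\tau_R$-semistable object
satisfies $\abs{u\ch(E)}_R\leq C\abs{Z(E)}$.
\end{proposition}

\begin{proof}
Put $\ell(\gamma):=Z(\gamma E)/Z(E)$. Since the intersection pairing on $\N$ is
perfect, it suffices to show that $\ell(\gamma)=O(R^{-j})$, uniformly in $E$, for
$\gamma$ in a basis of $\N^j$. This is trivial for $j=0$. For $j\geq1$ we use
descending induction on $j$. We may assume that $\gamma$ is the Chern character
of an element of $K_0(X)$.

Every rank-zero class in $K_0(X)$ has the form $[V]-\rk(V)[\cO_X]$ for a vector
bundle $V$. Indeed, these classes form a monoid. If $V$ is globally generated,
the kernel of its evaluation map gives the opposite class, and globally generated
bundles generate $K_0(X)$. So there are vector bundles $V,V'$ of ranks
$e,e'\geq1$ with
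\[
  \ch(V)=e+\gamma,\qquad\ch(V')=e'-\gamma.
\]
Put $W_{a,b}:=S^aV\otimes S^bV'$ and $p(a,b):=\ell(\ch W_{a,b})$.

Both $W_{a,b}$ and its dual are $C(a+b+1)$-regular. To see this, twist $V$ and $V'$,
or their duals, until they are ample, and apply Kodaira vanishing on the fibre
product of the two projective bundles. By Lemma~\ref{lem:tensor}, there is
$\eps>0$ such that, for large $R$ and $a+b\leq k:=\lfloor\eps R\rfloor$, the phases
of $E\otimes W_{a,b}$ are within $\frac13$ of the phase of $E$. In this range,
$\abs{p(a,b)}\leq2\re p(a,b)$. Since $V\oplus V'$ has the Chern character of a
trivial bundle, so do its symmetric powers. Therefore
\begin{equation}\label{eq:L1}
  \sum_{a+b\leq k}\abs{p(a,b)}
  \leq2\re\sum_{s=0}^k\ell\bigl(\ch S^s(V\oplus V')\bigr)
  =2\binom{k+e+e'}{e+e'}.
\end{equation}

By Grothendieck--Riemann--Roch, $\ch_i(S^aV)$ is a polynomial in $a\geq0$ of degree
at most $e-1+i$. The coefficient of $a^{e-1+i}$ is $h_i/(e-1+i)!$, where $h_i$ is
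the complete symmetric function of the Chern roots. Thus $p$ is a polynomial of
bounded degree. By \eqref{eq:L1}, the polynomial $k^{2-e-e'}p(kx,ky)$ has bounded
mean absolute value on the grid of mesh $1/k$ in the standard triangle. On a
finite-dimensional space of polynomials these discrete means converge to a norm,
uniformly on the unit sphere. Hence its coefficients are bounded. In particular,
the coefficient of $a^{e-1+j}b^{e'-1}$ in $p$ is $O(R^{-j})$.

Newton's identities give $h_j=(j-1)!\,\gamma$. So this coefficient equals
$\ell(c\gamma+\gamma')$ for a fixed $c>0$ and a fixed $\gamma'\in\N^{>j}$. By
induction $\ell(\gamma')=O(R^{-j-1})$, and the claim follows.
\end{proof}

Fix an open ball $\cB\subset\N^1$, centred at $0$, whose lattice translates cover
$\N^1$.

\begin{proposition}\label{prop:ray}
There are constants $R_0,K_0$ and a continuous path $\sigma(RH)\in\Per$, for
$R\geq R_0$, of class $e^{-iRH}$, such that $K_R(\sigma(RH))\leq K_0$. Every
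$\sigma(RH)^B$ is geometric, and $\dist(\sigma(RH)^B,\tau_R)\leq\frac14$ for
$B\in\cB$.
\end{proposition}

\begin{proof}
For $B\in3\cB$, the class $e^{-B-iRH}$ is obtained from that of $\tau_R$ by
multiplying by a bounded element of $1+\N^{>0}$. By Proposition~\ref{prop:support}
and \eqref{eq:norms}, Lemma~\ref{lem:ball} applies with $\rho=O(1/R)$. We get
stability conditions $\sigma^B$ of class $e^{-B-iRH}$, continuous in $(B,R)$, at
distance $O(1/R)$ from $\tau_R$. The bound of Proposition~\ref{prop:support}
persists along the deformation with a larger constant, so they are geometric by
Lemma~\ref{lem:points}.

The line bundles $M$ with $c_1(M)\in2\cB$ form a bounded family, so they have
bounded regularity. By Lemma~\ref{lem:tensor},
$\dist(\tau_R\otimes M,\tau_R)=O(1/R)$ uniformly in $M$. For $B\in\cB$, the
stability conditions $\sigma^B\otimes M$ and $\sigma^{B+c_1(M)}$ then have the same
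charge and distance less than $1$. They are equal by (S1). Hence the family on $\cB$
extends equivariantly to $\N^1$.
\end{proof}

\section{A tube theorem for stability conditions}\label{sec:tube}

\subsection{The maximum principle}

\begin{lemma}\label{lem:subharmonic}
Let $z\mapsto\sigma_z$ be a holomorphic map from a plane domain to $\Stab(X)$, with
classes $u_z$ and charges $Z_z$.
\begin{enumerate}[label=\textup{(\alph*)}]
  \item For $E\neq0$, the functions $\phi_z^+(E)$ and $-\phi^-_z(E)$ are subharmonic.
  \item The function $f(z):=\log\sup_{E\neq0}\abs{u_z\ch(E)}_R/m_z(E)$ is subharmonic.
\end{enumerate}
\end{lemma}

\begin{proof}
All these functions are continuous by (S2). Fix a point $z_0$.

For (a), choose a $\sigma_{z_0}$-stable object $S$ of phase $\phi^+_{z_0}(E)$ with a
non-zero map to $E$. Near $z_0$ it stays stable, so $\phi^+_z(E)\geq\phi_z(S)$, with
equality at $z_0$. Since $\phi_z(S)$ is harmonic, $\phi_z^+(E)$ satisfies the
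sub-mean inequality on small circles about $z_0$. The argument for $\phi^-$ is dual.

For (b) the supremum need not be attained, so we argue by descent. Choose a closed
disc about $z_0$ such that, for every $z$ in it and every $\sigma_z$-semistable $E$,
\begin{equation}\label{eq:small-disc}
  \abs{Z_{z_0}(E)-Z_z(E)}\leq\tfrac12\abs{Z_z(E)}.
\end{equation}
Let $\Delta$ be any closed disc inside it. Let $h$ be continuous on $\Delta$ and
harmonic in its interior, with $f\leq h$ on $\partial\Delta$. We must show that
$f\leq h$ on $\Delta$. Put
\[
  g_E(z):=\log\abs{u_z\ch(E)}_R-\log\abs{Z_z(E)}.
\]
This function is subharmonic wherever $Z_z(E)\neq0$.

Suppose that $g_E(z)>h(z)$ for some $z\in\Delta$ and some $\sigma_z$-stable $E$.
Choose such a pair with $\abs{Z_{z_0}(E)}$ minimal. This is possible because
\eqref{eq:small-disc} and the support property give
$\abs{\ch(E)}\leq C\abs{Z_{z_0}(E)}$. Let $G$ be the component containing $z$ of the
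set of interior points of $\Delta$ at which $E$ is stable. The object $E$ is
semistable on $\overline G$, so the maximum principle gives $z'\in\partial G$ with
$g_E(z')>h(z')$. Then $z'\notin\partial\Delta$, and so $E$ is strictly semistable
at $z'$.

The masses of the Jordan--H\"older factors $E_j$ at $z'$ add up to that of $E$.
Hence one of them satisfies $g_{E_j}(z')\geq g_E(z')>h(z')$. By
\eqref{eq:small-disc}, the numbers $Z_{z_0}(E_j)$ are non-zero and lie in a sector
of angle $\pi/3$. Thus $\abs{Z_{z_0}(E_j)}<\abs{Z_{z_0}(E)}$, contradicting
minimality.
\end{proof}

\subsection{Convexity}

A \emph{vertical segment} is a path $\sigma_t\in\Per$, $0\leq t\leq1$, of class
$ue^{-itD}$ for some $D\in\N^1$.

\begin{lemma}\label{lem:convex}
Along a vertical segment, the function $\log K_R(\sigma_t)$ is convex. For each
point $x\in X$, so is
\[
  \max_B\bigl(\phi^+_{\sigma_t^B}(\cO_x)-\phi^-_{\sigma_t^B}(\cO_x)\bigr).
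\]
\end{lemma}

\begin{proof}
Both functions are continuous, being maxima over the compact torus of $B$-fields.
For each $B$, the map $s+it\mapsto\sigma_t^{B+sD}$ is holomorphic on a strip. By
Lemma~\ref{lem:subharmonic}, each function is a supremum of subharmonic functions on
this strip, and is therefore subharmonic. It does not depend on $s$, so it is convex
in $t$.
\end{proof}

\begin{proposition}[Continuity principle]\label{prop:continuity}
Let $\alpha_s,\beta_s$, $0\leq s\leq1$, be paths in $\Per$ of classes $u_s$ and
$u_se^{-iD_s}$, with $D_s\in\N^1$. If $\alpha_0$ and $\beta_0$ are joined by a
vertical segment, then so are $\alpha_s$ and $\beta_s$ for every $s$.
\end{proposition}

\begin{proof}
Let $K$ bound $K_1$ on the two paths. Suppose that a vertical segment $\sigma_t$
joins $\alpha_s$ to $\beta_s$. Then $K_1(\sigma_t)\leq K$ by Lemma~\ref{lem:convex}.
There is $\delta>0$, independent of $s$, such that
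\[
  a_t:=u_{s'}u_s^{-1}e^{-it(D_{s'}-D_s)}
\]
satisfies $\abs{a_t-1}\leq1/(2K)$ whenever $\abs{s'-s}\leq\delta$. By
Lemma~\ref{lem:perturb}, $\sigma_t\langle a_t\rangle$ is a vertical segment. Its
endpoints are $\alpha_{s'}$ and $\beta_{s'}$, by uniqueness of lifts. Finitely many
such steps cover $[0,1]$.
\end{proof}

\begin{theorem}[Tube theorem]\label{thm:tube}
Let $u\in\N_\C$ be invertible. Consider a connected component of the set of periodic
stability conditions whose class is $ue^{-i\omega}$ for some $\omega\in\N^1$. The
map to $\omega$ is a homeomorphism from this component onto a convex open subset
of $\N^1$.
\end{theorem}

\begin{proof}
The map is a local homeomorphism, since $\Per$ is open. Join two points of the
component by a path $\beta_s$, and apply Proposition~\ref{prop:continuity} with the
constant path $\alpha_s=\beta_0$. The two points are then joined by a vertical
segment, which proves convexity. If they have the same $\omega$, this segment is
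constant, which proves injectivity.
\end{proof}

\section{The large-volume region}\label{sec:large}

The next lemma is an approximate, infinitesimal version of what Li calls the Bayer
property \cite{Li}. It holds for all periodic stability conditions with a
controlled support constant.

\begin{lemma}\label{lem:positivity}
Let $D$ be a very ample divisor and let $K\geq1$. There is $C$ such that, for large
$R$, for every $\sigma\in\Per$ with $K_R(\sigma)\leq K$, and for every
$\sigma$-semistable $E$,
\[
  \im\frac{Z(DE)}{Z(E)}\geq-\frac C{R^2}.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be the phase of $E$. For $\abs t\leq n$ and large $R$, uniqueness of lifts
gives $\sigma^{tD}=\sigma\langle e^{-tD}\rangle$, which is at distance at most
$\frac14$ from $\sigma$. For an integer $j$, the object $E(jD)$ is
$\sigma^{jD}$-semistable of phase $\phi$. So its $\sigma$-phases are within
$\frac14$ of $\phi$ when $\abs j\leq n$.

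Choose $n+1$ sections of $\cO_X(D)$ without common zeros. Their Koszul complex shows
that $E(D)$ is an iterated extension of the objects $E(-jD)[j]$, $0\leq j\leq n$.
Hence $E(D)\in\cP([\phi,\phi+\frac14])$, and $\im(Z(e^DE)/Z(E))\geq0$. It remains
to note that $\abs{Z((e^D-1-D)E)}\leq Ke^{\abs D}R^{-2}\abs{Z(E)}$, by
\eqref{eq:norms}.
\end{proof}

By Theorem~\ref{thm:tube} with $u=1$, the path of Proposition~\ref{prop:ray} extends
to a maximal family $\sigma(\omega)\in\Per$ of class $e^{-i\omega}$. It is defined on
a convex open set $\cK\subset\N^1$.

\begin{proposition}\label{prop:flow}
Let $D$ be a very ample divisor. For large $R$, the class $R(H+D)$ lies in $\cK$,
and $K_R(\sigma(R(H+D)))\leq2e^{\abs D}K_0$.
\end{proposition}

\begin{proof}
Lift the path $u_t=e^{-iR(H+tD)}$, $0\leq t\leq1$, to a path $\sigma_t\in\Per$
starting at $\sigma(RH)$. Suppose that the lift exists and satisfies
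$K_R\leq3e^{\abs D}K_0$ on $[0,t]$. Fix $B$, and let $Z_t$ be the charge of
$\sigma_t^B$. By Lemma~\ref{lem:positivity}, a semistable object $F$ satisfies
\[
  \frac d{dt}\log\abs{Z_t(F)}=R\im\frac{Z_t(DF)}{Z_t(F)}\geq-\frac CR
\]
on this interval. Apply this to the HN factors of an object $E$. By (S3), we get
$m_{\sigma_0^B}(E)\leq2m_{\sigma_t^B}(E)$ once $e^{C/R}\leq2$. Hence
\[
  \abs{u_te^{-B}\ch(E)}_R\leq e^{\abs D}\abs{u_0e^{-B}\ch(E)}_R
  \leq2e^{\abs D}K_0\,m_{\sigma^B_t}(E).
\]
So the assumed bound improves to $2e^{\abs D}K_0$. By continuity it holds wherever
the lift exists, and therefore the lift continues to $t=1$.
\end{proof}

\begin{proposition}\label{prop:region}
For every $R\geq R_0$ and every $\omega\in RH+\Nef$, one has $\omega\in\cK$ and
$K_R(\sigma(\omega))\leq K_0$.
\end{proposition}

\begin{proof}
The recession cone of a convex open set is closed, and contains the direction of
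every ray in the set. The rays spanned by the classes $D'=H+D$, with $D$ very
ample, are dense in $\Nef$. So Proposition~\ref{prop:flow} gives
$\cK+\Nef\subset\cK$.

Fix $R$. The function $f(\omega)=\log K_R(\sigma(\omega))$ is convex on $\cK$.
Since $K_R\leq K_T$ for $T\geq R$, Proposition~\ref{prop:flow} shows that $f(TD')$ is
bounded as $T\to\infty$. For $\omega\in\cK$ and $t\geq0$, it follows that
\[
  f(\omega+tD')=\lim_{T\to\infty}f\bigl((1-\tfrac tT)\omega+\tfrac tT\,TD'\bigr)
  \leq f(\omega).
\]
By density, $f$ is non-increasing in every nef direction. Finally,
$f(RH)\leq\log K_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Choose $R_1\geq R_0$ with $R_1\geq2K_0\sup\abs{U-1}$ and $\eps_XR_1\geq3K_0$. For
$\omega\in R_1H+\Nef$, apply Lemma~\ref{lem:ball} to $\sigma(\omega)^B$ and the class
$e^{-B-i\omega}U(B,\omega)$. By Proposition~\ref{prop:region}, $\rho\leq\frac12$.
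This gives a continuous family, whose masses are at least half of those of
$\sigma(\omega)^B$. Thus \eqref{eq:uniform-support} holds with $C=2K_0$.

The family and the deformation paths form a connected set containing
$\sigma(R_1H)$. On this set, $\abs{u\ch(E)}_{R_1}\leq3K_0\abs{Z(E)}$ for semistable
$E$, where $u$ is the class. All its members are geometric by
Lemma~\ref{lem:points}.
\end{proof}

\section{Passage to small volume}\label{sec:small}

Put $A=RH$. The charge $Z$ of $\sigma(A)^B$ has real part
$-\int e^{-B}\cos(A)\ch$. Its imaginary part is the first of the two forms
\[
  I_0:=\int_Xe^{-B}\sin(A)\ch,\qquad I_1:=\int_Xe^{-B}A\cos(A)\ch.
\]
For small $\delta$, the charge of class $e^{-B-i\delta A}\cos(A)$ is
$\re Z+i\delta I_1$ to first order. Our aim is therefore to replace $I_0$ by $I_1$.

\subsection{Strict positivity}

\begin{proposition}\label{prop:strict}
There are $c_0>0$ and $\eps_0\in(0,\frac13]$ with the following property. For large
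$R$ and all $B$, every $\sigma(A)^B$-semistable object $E$ with phase within $\eps_0$
of $\frac12$ satisfies $I_1(E)\geq c_0\abs{Z(E)}$.
\end{proposition}

\begin{proof}
Put $v_{R,B}(E):=R^n\psi_R^{-1}(e^{-B}\ch E)\in\N$. Define linear maps $\N\to\C$ by
\[
  Y(v):=-\int_Xe^{-iH}v,\qquad w(v):=-iY(Hv).
\]
For $v=v_{R,B}(E)$ we have $Z(E)=Y(v)$, $Z(AE)=Y(Hv)$ and $I_1(E)=\im w(v)$.

Consider the vectors $v_{R,B}(E)/\abs{Z(E)}$, where $R\geq1/\eps$, $B$ is arbitrary,
and $E$ is $\sigma(RH)^B$-semistable with phase within $\eps$ of $\frac12$. Let
$S_\eps$ be the closure of this set. It is compact by Proposition~\ref{prop:ray}.
On $S:=\bigcap_\eps S_\eps$ we have $Y=i$, and $\im w\geq0$ by
Lemma~\ref{lem:positivity}. By compactness, it suffices to show that $\im w>0$ on $S$.

Suppose not. Let $c=w(v)$, with $v\in S$, be the largest real number in $w(S)$. Then
$c$ is an extreme point of the convex hull $P$ of $w(S)$, and $Y((H-c)v)=0$. We
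claim that $(H-c)v\neq0$. Otherwise $Hv=0$, because $H$ is nilpotent, and $Y(v)$
would be real. So we can choose $\eta\in\N$ with $\int\eta(H-c)v=-1$.

Choose $R_k\to\infty$, $B_k$ and semistable objects $E_k$ as above, whose normalized
vectors $v_k$ tend to $v$ and whose phases $\phi_k$ tend to $\frac12$. Choose
$\delta_k\to0$ so slowly that
\[
  R_k^{-1}+\abs{v_k-v}+\abs{\phi_k-\tfrac12}=o(\delta_k).
\]
Put $\sigma_k=\sigma(R_kH)^{B_k}$ and
$\sigma_k'=\sigma_k\langle1+\delta_k\psi_{R_k}(e^{iH}\eta)\rangle$. By
Lemmas~\ref{lem:ball} and~\ref{lem:perturb}, $\sigma_k'$ is periodic,
$K_{R_k}(\sigma'_k)$ is bounded, and $\dist(\sigma_k,\sigma_k')=O(\delta_k)$. Its
charge is $Y_k\circ v_{R_k,B_k}$, where $Y_k(x)=Y(x)-\delta_k\int\eta x$.

The $\sigma'_k$-HN filtration of $E_k$ gives a decomposition $v_k=\sum_jx_j$. Write
\[
  Y_k(x_j)=i\mu_je^{i\theta_j},\qquad w_j:=\frac{Y_k(Hx_j)}{Y_k(x_j)},
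\]
with $\mu_j>0$ and $\theta_j=O(\delta_k)$. All estimates here are uniform in $j$.
Lemma~\ref{lem:positivity}, applied to $\sigma_k'$, gives $\im w_j\geq-C/R_k$.
Additivity gives $\sum_j\mu_j\to1$ and
\begin{equation}\label{eq:sum}
  \sum_j\mu_je^{i\theta_j}(w_j-c)=-iY_k((H-c)v_k)=-i\delta_k+o(\delta_k).
\end{equation}

Each of these factors has $\sigma_k$-phases $\frac12+O(\delta_k)$. So $x_j$ is a
positive multiple of a point of the convex hull of $S_{\eps_k}$, for some
$\eps_k\to0$. Hence the distance from $w_j$ to $P$ tends to zero. Consider the
measures that give weight $\mu_j$ to $w_j$. Any weak limit is a probability measure
on $P$, with barycentre $c$ by \eqref{eq:sum}. Since $c$ is extreme, this limit is
the point mass at $c$. Therefore $\sum_j\mu_j\abs{w_j-c}\to0$. The imaginary part of
the left-hand side of \eqref{eq:sum} is then
\[
  \sum_j\mu_j\bigl(\cos\theta_j\,\im w_j+\sin\theta_j\,(\re w_j-c)\bigr)
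  \geq-o(\delta_k).
\]
This contradicts \eqref{eq:sum}.
\end{proof}

\begin{proposition}\label{prop:xi}
For large $R$ there is a path $\xi_\mu\in\Per$, $0\leq\mu\leq1$, of class
\[
  w_\mu:=\cos A-i\bigl((1-\mu)\sin A+\mu A\cos A\bigr),
\]
with $\xi_0=\sigma(A)$ and $K_R(\xi_\mu)<\eps_XR$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:ray} there is $\lambda>0$, independent of $R$ and $B$, such
that $\lambda\abs{I_1}\leq\frac12\abs Z$ on semistable objects. Rescale
$\sigma(A)^B$ so that its charge becomes $Z'=\Lambda\re Z+iI_0$, where
$\Lambda=3/\sin(\pi\eps_0)$.

Let $E$ be $\sigma(A)^B$-semistable. If its phase is within $\eps_0$ of
$\frac12+\mathbb Z$, then $\abs{I_0(E)}\geq\frac12\abs{Z(E)}$, and
Proposition~\ref{prop:strict} gives
$\lambda c_0\leq\lambda I_1(E)/I_0(E)\leq1$. Otherwise
$\abs{Z'(E)}\geq3\abs{Z(E)}$. In both cases,
\[
  \abs{\lambda I_1(E)-I_0(E)}\leq\rho\abs{Z'(E)},\qquad
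  \rho:=\max\{1-\lambda c_0,\tfrac12\}<1.
\]
By Lemma~\ref{lem:perturb}, the segment from $Z'$ to $\Lambda\re Z+i\lambda I_1$
lifts to $\Per$. Rescaling and reparametrizing this lift gives $\xi_\mu$.

The constants $\lambda,\Lambda,\rho$ and the classes $\psi_R^{-1}w_\mu$ do not depend
on $R$. The mass bound in Lemma~\ref{lem:ball} therefore gives $K_R(\xi_\mu)\leq C$,
which is less than $\eps_XR$ for large $R$.
\end{proof}

\subsection{Construction of the family}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $R$ as in Proposition~\ref{prop:xi}, and put $u_r:=\cos A-ir\sin A$ for
$0\leq r\leq1$. Thus $u_1=e^{-iA}$ and $u_0=\cos A$. We deform $r$ from $1$ to $0$
at very large volume and at very small volume, and then fill in.

\emph{Large volume.} Choose $T\geq R_0$ such that $\eps_XT\geq3K_0$ and
$T\geq2K_0\abs{a-1}$ for all $a=u_r$ and $a=e^{-irA}$, $0\leq r\leq1$. As in the proof
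of Theorem~\ref{thm:large}, the stability conditions
$\sigma(\omega)\langle\cos A\rangle$, for $\omega\in TH+\Nef$, are periodic, and they
are geometric for all $B$-fields. By Theorem~\ref{thm:tube} with $u=\cos A$, they
extend to a maximal family $\sigma_{0,\omega}$ over a convex open set $\cK'$. Since
$\cK'$ contains $TH+\Nef$, we have $\cK'+\Nef\subset\cK'$. Define
$\sigma_{B,\omega}:=(\sigma_{0,\omega})^B$.

Put $\beta_r:=\sigma(TH)\langle u_r\rangle$. Then $\beta_0=\sigma_{0,TH}$, and
$\beta_1=\sigma(TH+A)$ by uniqueness of lifts.

\emph{Small volume.} For $\delta\geq0$ and $(r,\delta)\neq(0,0)$, consider
\[
  u_re^{-i\delta A}
  =(\cos A\cos\delta A-r\sin A\sin\delta A)
  -i(r\sin A\cos\delta A+\cos A\sin\delta A).
\]
If we divide the imaginary part by $r+\delta$, this class becomes $w_\mu+O(\delta)$
with $\mu=\delta/(r+\delta)$, uniformly in $r$. For $\delta$ small, deform $\xi_\mu$
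to that class by Lemma~\ref{lem:perturb}, and then multiply the imaginary part by
$r+\delta$. This gives $\alpha_{r,\delta}\in\Per$ of class $u_re^{-i\delta A}$,
continuous in $(r,\delta)$. The inequality $K_R<\eps_XR$ survives the small
deformation, so all $\alpha^B_{r,\delta}$ are geometric by Lemma~\ref{lem:points}.
Since $\alpha_{1,0}=\sigma(A)$, uniqueness of lifts gives
$\alpha_{1,\delta}=\sigma(A+\delta A)$.

\emph{Filling in.} Fix a small $\delta>0$. By convexity of $\cK$, a vertical segment
joins $\alpha_{1,\delta}$ to $\beta_1$. By Proposition~\ref{prop:continuity}, with
$D_s=TH-\delta A$, a vertical segment joins $\alpha_{0,\delta}$ to $\beta_0$. Hence
\begin{equation}\label{eq:small}
  \delta A\in\cK',\qquad\sigma_{0,\delta A}=\alpha_{0,\delta}.
\end{equation}
Every ample class lies in $\delta A+\Nef$ for small $\delta$, so $\Amp\subset\cK'$.
This proves (a) and (c). The map is a holomorphic embedding, because the class
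$e^{-B-i\omega}\cos A$ is holomorphic in $B+i\omega$ and its degree-one part is
$-(B+i\omega)$.

\emph{Skyscraper sheaves.} Every ample $\omega$ lies on a segment from some small
$\delta A$ to a point of $TH+\Nef$. At both ends $\cO_x$ is stable for all $B$. By
Lemma~\ref{lem:convex}, it is semistable on all of $\N^1+i\Amp$.

Suppose that $\cO_x$ is strictly semistable at some point, and let $S$ be a stable
proper subobject of the same phase. Nearby, $S$ stays stable and maps non-trivially
to $\cO_x$. So the pluriharmonic function $\phi(S)-\phi(\cO_x)$ is non-positive
there and vanishes at the point. It therefore vanishes identically, and $\cO_x$ is
not stable nearby. Thus the locus where $\cO_x$ is not stable is open as well as
closed. It misses the large-volume region, so it is empty. The phase is $1$ by
continuity, which proves (b).
\end{proof}

\section{Consequences for line bundles}\label{sec:consequences}

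\subsection{A Poisson estimate for phases}

For $E\neq0$ and $B\in\N^1$, let $p^-_B(E)$ be the largest integer and $p^+_B(E)$ the
smallest integer such that the $\sigma(A)^B$-phases of $E$ lie in the open interval
$(p_B^-(E)-\frac12,\ p^+_B(E)+\frac12)$. These integers control the phases of $E$ at
every scale.

\begin{proposition}\label{prop:poisson}
For all $E\neq0$, $B\in\N^1$ and $\omega\in\Amp$, the extreme
$\sigma_{B,\omega}$-phases of $E$ satisfy
\[
  \frac1\pi\int_\R\frac{p^-_{B+x\omega}(E)}{1+x^2}\,dx
  \leq\phi^-_{B,\omega}(E)\leq\phi^+_{B,\omega}(E)
  \leq\frac1\pi\int_\R\frac{p^+_{B+x\omega}(E)}{1+x^2}\,dx.
\]
\end{proposition}

\begin{proof}
We prove the first inequality; the last is symmetric. For small $\delta>0$, the
class $\omega_\delta=\omega-\delta A$ is ample. Restrict the family to the half-plane
$B+i\delta A+z\omega_\delta$, $\im z\geq0$. There $\phi^-(E)$ is continuous and
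superharmonic, and it is bounded by \eqref{eq:amplitude}, independently of $\delta$.
Evaluating at $z=i$ gives
\[
  \phi^-_{B,\omega}(E)\geq\frac1\pi\int_\R
  \frac{\phi^-_{B+x\omega_\delta,\,\delta A}(E)}{1+x^2}\,dx.
\]

Fix $x$, and put $B'=B+x\omega$ and $p=p^-_{B'}(E)$. Along the path $\xi_\mu^{B'}$ the
real part of the charge is constant. On each closed subinterval given by (S3),
$\phi^-(E)$ is the phase of one semistable object. So it either stays at a point of
$\frac12+\mathbb Z$ or avoids that set. Hence $\phi^-(E)>p-\frac12$ holds for
$\xi_1^{B'}$ too.

By \eqref{eq:small}, $\sigma_{B+x\omega_\delta,\delta A}$ is obtained from a stability
condition tending to $\xi_1^{B'}$ by multiplying the imaginary part by $\delta$. As
$\delta\to0$, this rescaling contracts compact subsets of $(p-\frac12,p+\frac12)$ to
$p$. Therefore
\[
  \liminf_{\delta\to0}\phi^-_{B+x\omega_\delta,\,\delta A}(E)\geq p,
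\]
and Fatou's lemma finishes the proof.
\end{proof}

\subsection{The large-scaling limit}

As in \cite{Totaro}, a resolution of the diagonal turns $q$-ampleness into a
statement about generation.

\begin{lemma}\label{lem:q-ample}
Let $M_k$ be line bundles such that $c_1(M_k)/k$ converges to a $q$-ample class. For
the fixed stability condition $\tau_R$,
\[
  \liminf_k\phi^-(M_k)\geq1-q,\qquad\limsup_k\phi^+(M_k^{-1})\leq1-n+q.
\]
\end{lemma}

\begin{proof}
Suppose first that the limit is ample. By Kodaira vanishing, $M_k$ and
$M_k\otimes K_X$ are $(-m_k)$-regular for some $m_k\to\infty$. Their direct images
thus have resolutions whose $j$th term is a sum of copies of
$\cO_{\PP^d}(m_k-j)$, for $0\leq j\leq d$. Theorem~\ref{thm:Li}(b) gives
$\phi^-(M_k)\geq1-o(1)$. By Grothendieck duality, $\iota_*M_k^{-1}$ is an iterated
extension of the objects $\cO_{\PP^d}(j-m_k-d-1)[d-n-j]$. Hence
$\phi^+(M_k^{-1})\leq1-n+o(1)$.

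In general, write $M_k=M^m\otimes N_k$, where $M$ is $q$-ample,
$m=\lfloor ck\rfloor$ with $c>0$, and $c_1(N_k)/k$ converges to an ample class.
Resolve the structure sheaf of the diagonal of $X\times X$ for $2n+1$ steps, the
$j$th term being a sum of copies of $\cO_X(-a_j)\boxtimes\cO_X(-a_j)$. Apply the
corresponding integral transforms to $M^m$, and tensor by $N_k$. This exhibits $M_k$
as an iterated extension of the objects
\[
  H^i(M^m(-a_j))\otimes N_k(-a_j)[j-i]\qquad(0\leq j\leq2n)
\]
and one object of $\mathrm D^{\leq-n-1}$. For large $k$, only $i\leq q$ occurs. The
ample case and \eqref{eq:amplitude} give the first inequality. For the second,
dualize this filtration, and note that the dual of the last object lies in
$\mathrm D^{\geq n+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:line-bundles}]
Fix $x\in\R$ and put $\beta=\alpha-x\omega$. Choose line bundles $M_k$ with
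$B_k:=c_1(M_k)-k\beta\in\cB$. Tensoring by $M_k\otimes L^{-k}$ gives
\[
  p^\pm_{kB+xk\omega}(L^k)=p^\pm_{B_k}(M_k).
\]
By Proposition~\ref{prop:ray}, $\dist(\sigma(A)^{B_k},\tau_R)\leq\frac14$. Applying
Lemma~\ref{lem:q-ample} to $M_k$ and to $M_k^{-1}$, we get for large $k$
\[
  p^-_{B_k}(M_k)\geq1-q(\beta),\qquad p^+_{B_k}(M_k)\leq1-n+q(-\beta).
\]
By \eqref{eq:amplitude}, the integers $p^\pm_{B_k}(M_k)$ are bounded independently of
$k$ and $x$. The two estimates now follow from Proposition~\ref{prop:poisson} and
Fatou's lemma. Subtracting them gives the last assertion.
\end{proof}

\end{document}
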